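\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definit}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Cat}{\mathrm{Cat}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Soap bubbles and catenoidal necks: optimal topological rigidity}
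\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed embedded hypersurface of $\RR^{n+1}$ with bounded area and almost constant mean curvature is known to be close to a union of tangent spheres. We determine what happens at the points of tangency. If the mean curvature has a Dini modulus of continuity, then at each of these points either the two sheets stay apart or they are joined by exactly one neck, and that neck is a catenoid. No assumption is made on the genus, the Morse index, the second fundamental form or the dimension $n\ge2$.

It follows that the topology is bounded in terms of the area, and that the total curvature is quantized. The Dini condition is necessary: for any other modulus, arbitrarily many handles can be hidden between two spheres.

The proof rests on a regularity theorem at nondegenerate touching points of boundaries with prescribed mean curvature, and on a two-point reflection principle that tolerates a non-constant mean curvature.
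\end{abstract}

\keywords{Alexandrov's Soap Bubble Theorem, bubbling, neck analysis, catenoid, stability, moving spheres}
\subjclass{Primary 53A10, 35B35; Secondary 49Q20, 35J93}

\maketitle
\raggedbottom

\section{Introduction}

Let $n\ge2$, and let $\Om\subset\RR^{n+1}$ be a bounded domain with connected boundary $\Ga$ of class $C^2$. We denote by $\nu$ the outer unit normal, by $A$ the second fundamental form, by $\mathring A$ its trace-free part, and by $H=\tr A$ the mean curvature, so that $H=n$ on the unit sphere. Alexandrov's Soap Bubble Theorem \cite{Ale} says that $\Ga$ is a sphere if $H$ is constant.

When $H$ is only close to a constant, there are two regimes. In the first, a bound such as a uniform sphere condition keeps $\Ga$ near a single sphere. Optimal estimates are then available: see \cite{CV,MP}, the recent papers \cite{FZ,GP}, and the work of Poggesi \cite{Pog}, which covers convex cones and singles out the other regime as the one still to be understood. In the second regime \emph{bubbling} occurs. Ciraolo and Maggi \cite{CM} proved that $\Ga$ is close to finitely many tangent spheres of equal radii, and that it is a graph over them outside small caps; see also \cite{DM,JN} for weaker norms.

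These results do not describe $\Ga$ inside the caps, where all of its topology and curvature are concentrated. In the examples obtained by gluing \cite{Kap,BuM}, each cap contains one small catenoid. However, a bound on $H$ alone allows infinitely many necks to accumulate \cite[Section 6.1]{Bra}. The neck analyses known to us assume a bound on the genus \cite{Sun} or on the Morse index \cite{BST,Sat,AMM}; in particular, Bourni, Sharp and Tinaglia \cite{BST} obtain catenoids in ambient dimension at most seven under an index bound. Here we show that no such assumption is needed, and we identify the exact regularity of $H$ under which the picture given by the examples is the only one.

A \emph{modulus} is a continuous, concave, nondecreasing function $\om$ on $[0,\infty)$ that vanishes only at $0$. It is \emph{Dini} if $\int_0^1\om(s)\,ds/s<\infty$; every H\"older modulus is Dini. We set
$$
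[H]_\om=\sup_{x\ne x'}\frac{|H(x)-H(x')|}{\om(|x-x'|)} .
$$
We write $x=(y,z)\in\RR^n\times\RR$ and $\pi(x)=y$, and $B_r(y)$ is a ball in $\RR^n$. By $\Cat$ we denote the catenoid with axis $\{y=0\}$ and waist $\{|y|=1,\ z=0\}$.

\begin{definit}\label{def:neck}
Suppose that hypersurfaces $\Ga_k$ converge near the origin to the union of two graphs $u^-\le u^+$, with $u^\pm(0)=0$ and $\na u^\pm(0)=0$. We say that $\Ga_k$ has \emph{a single catenoidal neck} there if there are $r_0>0$, points $x_k=(y_k,z_k)\to0$ and radii $a_k\to0$ such that, inside $B_{r_0}\times(-r_0,r_0)$:
\begin{enumerate}[(N1)]
\item for every $R\ge2$, the whole part of $\Ga_k$ over $B_{Ra_k}(y_k)$, rescaled by $x\mapsto(x-x_k)/a_k$, converges in $C^2$ with multiplicity one to the part of $\Cat$ over $B_R$;
\item the part of $\Ga_k$ over $B_{r_0}\setminus B_{2a_k}(y_k)$ consists of two graphs $u_k^-<u_k^+$, and uniformly in $y$
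$$
|\na u_k^\pm(y)-\na u^\pm(y)|\le o(1)+C\Big(\frac{a_k}{|y-y_k|}\Big)^{n-1}.
$$
\end{enumerate}
\end{definit}

Given unit balls with disjoint interiors and a set $\cE$ of points at which two of them touch, the \emph{graph of $\cE$} has the balls as vertices and the points of $\cE$ as edges. We write $\#^b(\Sph^1\times\Sph^{n-1})$ for the connected sum of $b$ copies of $\Sph^1\times\Sph^{n-1}$, which is $\Sph^n$ if $b=0$.

\begin{thm}[Structure of bubbling in the Soap Bubble Theorem]\label{thm:main}
Let $\om$ be a Dini modulus. Let $\Ga_k\subset\RR^{n+1}$ be closed connected embedded $C^2$ hypersurfaces with
$$
\sup_k\big(|\Ga_k|+[H_k]_\om\big)<\infty,\qquad \ve_k:=\|H_k-n\|_{L^\infty(\Ga_k)}\to0 .
$$
Then, up to translations and a subsequence, there are $m$ unit balls with disjoint interiors, and a set $\cE$ of touching points with connected graph, such that the following hold.
\begin{enumerate}[(i)]
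\item $\Ga_k$ converges to the union of the $m$ spheres in Hausdorff distance, and $|\Ga_k|\to m|\Sph^n|$. Away from $\cE$ it consists of one graph over each sphere, and these graphs tend to zero in $C^2$.
\item At each $p\in\cE$, $\Ga_k$ has a single catenoidal neck, whose radius satisfies $a_{k,p}^{\,n-1}\le C\ve_k$.
\item For large $k$, $\Ga_k$ is diffeomorphic to $\#^b(\Sph^1\times\Sph^{n-1})$ with $b=\#\cE-m+1$. Moreover,
$$
\int_{\Ga_k}|\mathring A|^n\to\#\cE\int_{\Cat}|A|^n .
$$
\end{enumerate}
\end{thm}

\begin{cor}[Topological stability]\label{cor:top}
Given $n\ge2$, $\Lambda\ge1$ and a Dini modulus $\om$, there is $\ve>0$ with the following property. If
$$
|\Ga|\le\Lambda|\Sph^n|,\qquad [H]_\om\le\Lambda,\qquad \|H-n\|_{L^\infty(\Ga)}\le\ve,
$$
then $\Ga$ is diffeomorphic to $\#^b(\Sph^1\times\Sph^{n-1})$ for some $b\le 3^{n+1}\Lambda/2$. If $\Lambda<3$, then $\Ga$ is diffeomorphic to $\Sph^n$.
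\end{cor}

Both the hypothesis and the conclusion of Theorem \ref{thm:main} are optimal.

\begin{thm}[Optimality]\label{thm:sharp}
\leavevmode
\begin{enumerate}[(i)]
\item Let $\om$ be a modulus that is not Dini. For every $\ve>0$ and every $b\in\mathbb N$ there is a smooth embedded $\Ga$, diffeomorphic to $\#^b(\Sph^1\times\Sph^{n-1})$, with
$$
|\Ga|\le2|\Sph^n|+\ve,\qquad \|H-n\|_{L^\infty(\Ga)}+[H]_\om\le\ve .
$$
\item Every finite family of unit balls with disjoint interiors, with any set $\cE$ whose graph is connected, arises in Theorem \ref{thm:main} from a sequence such that $H_k-n\to0$ in the Lipschitz norm.
\end{enumerate}
\end{thm}

Thus the Soap Bubble Theorem is topologically stable for the modulus $\om$ if and only if $\om$ is Dini. In particular, uniform smallness of $H-n$ gives no control of the topology. The threshold $3$ in Corollary \ref{cor:top} is also sharp, as three mutually tangent balls show.

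Theorem \ref{thm:main} follows from a local statement, in which the mean curvature need not be close to a constant. It is a counterpart of Allard's theorem \cite{All} at a point of density two.

\begin{thm}[Regularity at a nondegenerate touching point]\label{thm:local}
Let $\cC=B_1\times(-1,1)$. Let $u^\pm\in C^2(\ol B_1)$ satisfy $|u^\pm|<1$, $u^-<u^+$ away from $0$, and
$$
u^\pm(0)=0,\qquad \na u^\pm(0)=0,\qquad \na^2(u^+-u^-)(0)\ \text{ is positive definite.}
$$
Set $\Om=\{x\in\cC: z>u^+(y)\text{ or }z<u^-(y)\}$. Let $\Om_k\subset\cC$ be open sets with $C^2$ relative boundaries $\Ga_k$ such that, for a Dini modulus $\om$,
$$
|\Om_k\triangle\Om|\to0,\qquad |\Ga_k|\to|\pa\Om\cap\cC|,\qquad \sup_k\big(\|H_k\|_{L^\infty}+[H_k]_\om\big)<\infty .
$$
Then, along a subsequence, one of the following holds near the origin.
\begin{enumerate}[(a)]
\item $\Ga_k$ consists of two disjoint graphs, which converge to $u^\pm$ in $C^2$.
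\item $\Ga_k$ has a single catenoidal neck, and
\begin{equation}\label{eq:energy}
\lim_{r\to0}\limsup_{k\to\infty}\Big|\int_{\Ga_k\cap\{|x|<r\}}|\mathring A|^n-\int_{\Cat}|A|^n\Big|=0 .
\end{equation}
\end{enumerate}
\end{thm}

Let us describe the proof. We blow up at the diameter of the set where $\Ga_k$ is steep. If the limit is not flat, it is a stationary varifold with two ends, and it turns out to be a catenoid. This step follows Schoen's argument \cite{Sch}, which was extended to singular minimal surfaces by Haslhofer, Hershkovits and White \cite{HHW} and by Bernstein and Maggi \cite{BeM}.

The main difficulty is that the limit may be a double plane, concealing a cloud of much smaller necks about which nothing is known. Balancing of forces \cite{KKS,Tra} suggests why this cannot happen: the outermost neck is pulled inward both by the other necks and by the convexity of the gap between the sheets. But single necks cannot be isolated at this stage. We use instead a reflection principle, Lemma \ref{lem:chord}, which combines McCuan's spherical reflections \cite{McC} with the doubling of variables \cite{CIL}. It applies whenever the oscillation of $H$ is small compared with the rate at which the gap opens. The Dini condition ensures that the gap stays strictly convex at all scales.

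Section \ref{sec:chord} contains the reflection principle, and Section \ref{sec:estimates} sets up the blow-up. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and Theorem \ref{thm:main} and Corollary \ref{cor:top} in Section \ref{sec:global}. Section \ref{sec:sharp} is devoted to Theorem \ref{thm:sharp}. In Section \ref{sec:remarks} we discuss capillary drops, convex cones and the limits of our results.

\section{A two-point reflection principle}\label{sec:chord}

Let $U\subset\RR^{n+1}$ be open, and let $\Om\subset U$ be open with $C^2$ relative boundary $\Ga$. A pair $(x,x')$ of distinct points of $U$ is a \emph{reversed chord} if $x\in\Om\cup\Ga$ and $x'\notin\Om$. Its \emph{direction} is $(x-x')/|x-x'|$, and its midpoint is denoted by $\bar x$.

\begin{lem}[Reflection principle]\label{lem:chord}
There is $c_0=c_0(n)>0$ with the following property. Let $U$ have diameter at most $D$, and let $\theta>0$ satisfy
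\begin{equation}\label{eq:small}
\theta\le c_0,\qquad D\sup_\Ga|H|\le c_0,\qquad D\osc_\Ga H\le c_0\,\theta .
\end{equation}
Let $e$ be a unit vector and $t\in\RR$. Assume that a compact set $Z\subset U$ contains the endpoints of every reversed chord whose direction is within $\theta$ of $e$ and whose midpoint satisfies $\bar x\cdot e\ge t-\theta D$. Then there is no reversed chord with direction $e$ and $\bar x\cdot e\ge t$.
\end{lem}

\begin{proof}
We may assume $D=1$. Suppose that $(x_0,x_0')$ is such a chord. Let $R=M/\theta$, where $M$ is a large absolute constant, and move the origin to $\bar x_0-Re$. Then $U$ lies within distance $1$ of $Re$. Write $\hat x=x/|x|$ and $x^\rho=\rho^2x/|x|^2$. We call a reversed chord \emph{$\rho$-bad} if
$$
|x'|<\rho<|x|\qquad\text{and}\qquad |x^\rho-x'|\le\delta(x'):=\frac{(\rho-|x'|)^2}{R}.
$$
The chord $(x_0,x_0')$ is $\rho_0$-bad for $\rho_0=\sqrt{|x_0||x_0'|}\ge R-1/R$.

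For a $\rho$-bad chord put $s=\rho-|x'|\in(0,1)$. Then $|x|-\rho=s(1+O(1/R))$. Hence the direction of the chord is $\hat x+O(s/R)=e+O(1/R)$, and $\bar x\cdot e=\rho+O(1/R)$. If $M$ is large enough, all $\rho$-bad chords with $\rho\ge\rho_0$ therefore have their endpoints in $Z$.

From now on, $\rho$ is the supremum of the levels that admit a bad chord. Let $(x,x')\in Z\times Z$ be a limit of bad chords whose levels tend to $\rho$.

\smallskip
\emph{Case 1: $x=x'$.} Then $x\in\Ga$ and $|x|=\rho$. The directions of the chords tend to $\hat x$, so $\nu(x)\cdot\hat x\le0$.

If $\nu(x)\cdot\hat x<0$, then for small $\tau>0$ the chord $((1+\tau)x,x)$ is bad at the level $\rho\sqrt{1+\tau}$, a contradiction.

If $\nu(x)\cdot\hat x=0$, take a $C^2$ curve $\gamma(\tau)=\rho\exp(\tau)\,\vartheta(\tau)$ in $\Ga$, with $|\vartheta|=1$, $\gamma(0)=x$ and $\vartheta'(0)=0$. For $\kappa,\tau>0$ consider the chord $\big(\gamma(\kappa\tau+\tau),\gamma(\kappa\tau-\tau)\big)$ at the level $\rho\exp(\kappa\tau)$. The two sides of the inequality that defines badness are
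$$
2\kappa\rho|\vartheta''(0)|\tau^2+o(\tau^2)\qquad\text{and}\qquad \rho^2\tau^2/R+o(\tau^2).
$$
So this chord is bad if first $\kappa$ and then $\tau$ are small, again a contradiction.

\smallskip
\emph{Case 2: $x\ne x'$.} Then $(x,x')$ is $\rho$-bad. Let $\Om^*$ be the image of $\Om\cup\Ga$ under the inversion, and let $p=x^\rho$. By the maximality of $\rho$, the function
$$
F(\xi,\xi')=|\xi-\xi'|-\delta(\xi'),\qquad \xi\in\Om^*,\quad \xi'\notin\Om,
$$
has a local minimum at $(p,x')$, with value $0$. Put $\mathbf n=(x'-p)/|x'-p|$, and note that $|\na\delta(x')|=2s/R$. The first-order conditions say that $x,x'\in\Ga$, that $\mathbf n$ is the outer normal of $\Om^*$ at $p$, and that
$$
\mathbf n-\na\delta(x')=\lambda\,\nu(x'),\qquad \lambda=1+O(1/R).
$$
The chord is not bad at larger levels. Differentiating in $\rho$ we get $-2\,\mathbf n\cdot p/\rho-2s/R\ge0$. Hence
$$
\mu:=-\mathbf n\cdot\hat p\in[0,1],\qquad \nu(x)\cdot\hat x=\mu,\qquad \nu(x')\cdot\hat x'=-\mu+O(1/R).
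$$

Let $\alpha$ be the angle between $\mathbf n$ and $\nu(x')$, so that $\sin\alpha\le 2s/R$. Choose orthonormal bases $X_i$ of $\mathbf n^\perp$ and $Y_i$ of $\nu(x')^\perp$ with $Y_i=X_i$ for $i<n$ and $Y_n=\cos\alpha\,X_n\pm\sin\alpha\,\mathbf n$. Differentiate $F$ twice along the geodesics of $\pa\Om^*$ and $\Ga$ with velocities $X_i$ and $Y_i$, and sum over $i$. If $H^*$ is the mean curvature of $\pa\Om^*$, we obtain
\begin{equation}\label{eq:second}
H^*(p)-\lambda H(x')\ \ge\ \sum_{i=1}^n\na^2\delta(x')(Y_i,Y_i)-\frac{(1-\cos\alpha)^2}{s^2/R}\ \ge\ \frac2R(1-\mu^2)-\frac{C}{R^2}.
\end{equation}
Here we used $1-\cos\alpha\le4s^2/R^2$ and $\na^2\delta(x')=\frac2R\,\hat x'\otimes\hat x'+O(R^{-2})$. On the other hand, the transformation law of the mean curvature under inversion gives
$$
H^*(p)=\frac{|x|^2H(x)-2n\,x\cdot\nu(x)}{\rho^2}=\big(1+O(1/R)\big)\Big(H(x)-\frac{2n\mu}{R}\Big).
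$$
Since $1-\mu^2+n\mu\ge1$, we deduce from \eqref{eq:second} that
$$
R\osc_\Ga H+C\sup_\Ga|H|+\frac CR\ge2 .
$$
As $R=M/\theta$, this contradicts \eqref{eq:small} when $c_0$ is small.
\end{proof}

\section{Estimates near a touching point}\label{sec:estimates}

\subsection{Setting}
We write $\cM u=\dv\big(\na u/\sqrt{1+|\na u|^2}\big)$. We let $G$ be the radial function on $\RR^n$ with radial derivative $|y|^{1-n}$, that is, $G=\log|y|$ if $n=2$ and $G=|y|^{2-n}/(2-n)$ otherwise. Besides the monotonicity formula, the constancy theorem, Allard's theorem \cite{All,Sim} and linear elliptic theory \cite{GT}, we use two classical facts.
\begin{enumerate}[(F1)]
\item Solutions of $\cM u=g$ with $|\na u|$ and $|g|$ bounded satisfy interior $C^{1,\gamma}$ estimates. If also $[g]_\om$ is bounded and $\om$ is Dini, then $\na^2u$ has an interior bound and an interior modulus of continuity depending only on these data \cite{GT,Wan}.
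\item If $\cM u=0$ outside a compact set and $\na u$ is bounded, then $\na u$ has a limit at infinity \cite{Ber,Mos}. If the limit is zero, then by \cite[Section 2]{Sch}
\begin{equation}\label{eq:expansion}
u=b+a\,G(y)+\frac{\mathbf p\cdot y}{|y|^n}+\mathcal R(y),\qquad |\mathcal R|+|y||\na\mathcal R|\le C|y|^{-n},
\end{equation}
for some $a,b\in\RR$ and $\mathbf p\in\RR^n$.
\end{enumerate}

In this section and the next, the assumptions of Theorem \ref{thm:local} are in force, $\Lambda\ge1$ is a bound for $|H_k|$, and we pass to subsequences without notice.

Since the perimeters converge, $\Ga_k$ converges as a varifold to the sum of the two graphs. By monotonicity it converges locally in Hausdorff distance. By Allard's theorem and (F1), it converges in $C^2$ with multiplicity one away from the origin. We extend $H_k$ to $\RR^{n+1}$ keeping its bounds, and assume that it converges locally uniformly to some $H_\infty$. Then $\cM u^\pm=\pm H_\infty(y,u^\pm)$. Setting $Q^\pm=\pm\na^2u^\pm(0)$ and $H_0=H_\infty(0)$, we have
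\begin{equation}\label{eq:Q}
\tr Q^+=\tr Q^-=H_0,\qquad Q:=Q^++Q^-\ \text{ is positive definite.}
\end{equation}

Fix $r_0\le1/(8\Lambda)$ such that $|\na u^\pm|\le1/4$ in $B_{2r_0}$. We only consider the part of $\Ga_k$ in $\ol B_{r_0}\times[-r_0,r_0]$. The top and bottom faces of this cylinder lie in $\Om_k$. The \emph{steep set}
$$
S_k=\{x\in\Ga_k:|\nu(x)\cdot e_{n+1}|<1/2\}
$$
shrinks to the origin. If it is empty, then $\pi:\Ga_k\to\ol B_{r_0}$ is a covering with two sheets of slope at most $\sqrt3$, and (F1) gives alternative (a).

We thus assume $S_k\ne\emptyset$. After a translation that tends to zero, we have $0\in S_k$. Let
$$
K_k=\text{the closed convex hull of }\pi(S_k),\qquad d_k=\operatorname{diam}K_k .
$$
Then $0<d_k\to0$. By the same covering argument, over the connected set $\ol B_{r_0}\setminus K_k$ the hypersurface consists of two graphs $u_k^-<u_k^+$, with
$$
|\na u_k^\pm|\le\sqrt3,\qquad \cM u_k^\pm=\pm H_k(y,u_k^\pm).
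$$
Let $U_k^+(y)$ and $U_k^-(y)$ be the largest and the smallest height of a point of $\Ga_k$ over $y$. If there is no such point, we set $U_k^\pm(y)=\mp\infty$. Outside $K_k$ we have $U_k^\pm=u_k^\pm$.

A point $(q,z')\notin\Om_k$ satisfies $U_k^-(q)\le z'\le U_k^+(q)$. Hence, if $x=(p,z)$ and $x'=(q,z')$ form a reversed chord and $p\notin K_k$, then
\begin{equation}\label{eq:chordgraph}
\pm\big(u_k^\pm(p)-U_k^\pm(q)\big)\le\pm(z-z')\qquad\text{for one of the two signs.}
\end{equation}

\begin{lem}[Height estimate]\label{lem:height}
Let $B\subset B_{r_0}$ be an open ball of radius $r$ containing $K_k$, and let $L$ be affine with $|\na L|\le1/2$. Then
$$
\pm(U_k^\pm-L)\le\max_{\pa B}\big(\pm(u_k^\pm-L)\big)+\Lambda r^2\qquad\text{in }\ol B .
$$
\end{lem}

\begin{proof}
Let $y_0$ be the center of $B$, and let $\psi=\pm(z-L(y))+\Lambda|y-y_0|^2$. Then $|\na\psi|<2$, so $\Delta_{\Ga_k}\psi\ge2(n-1)\Lambda-\Lambda|\na\psi|>0$. The claim follows from the maximum principle.
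\end{proof}

\subsection{Comparison with regular solutions}
The next lemma compares each sheet with a solution defined on the whole ball, whose Hessian at the origin is close to that of the limit.

\begin{lem}\label{lem:comparison}
There are functions $v_k^\pm$ on $\ol B_{r_0}$, converging to $u^\pm$ in $C^1(\ol B_{r_0})$ and in $C^2_{\rm loc}(B_{r_0})$, such that $w_k^\pm=u_k^\pm-v_k^\pm$ vanishes on $\pa B_{r_0}$ and
\begin{equation}\label{eq:linear}
\dv(\mathbf a_k^\pm\na w_k^\pm)=
\begin{cases}
0&\text{in }B_{r_0}\setminus B_{2d_k},\\
o(1)&\text{uniformly in }B_{2d_k}\setminus K_k .
\end{cases}
\end{equation}
The matrices $\mathbf a_k^\pm$ are uniformly elliptic. They are smooth functions of $(\na u_k^\pm,\na v_k^\pm)$, equal to the identity at $(0,0)$. Moreover, each $w=w_k^\pm$ satisfies
\begin{equation}\label{eq:onesided}
\text{either}\quad w\ge\min_{\pa B_{3d_k}}w\quad\text{or}\quad w\le\max_{\pa B_{3d_k}}w\qquad\text{in }B_{r_0}\setminus B_{3d_k}.
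\end{equation}
\end{lem}

\begin{proof}
On the annulus $2d_k\le|y|\le r_0$ the function $u_k^\pm$ is uniformly Lipschitz, so $H_k(y,u_k^\pm(y))$ has modulus $C\om$ there. Extend it to a function $g_k^\pm$ on $\ol B_{r_0}$ with the same modulus. By equicontinuity, $g_k^\pm\to\pm\cM u^\pm$ uniformly. The implicit function theorem in $W^{2,p}$, $p>n$, gives solutions of
$$
\cM v_k^\pm=\pm g_k^\pm\ \text{ in }B_{r_0},\qquad v_k^\pm=u_k^\pm\ \text{ on }\pa B_{r_0},
$$
that converge to $u^\pm$ in $W^{2,p}$. By (F1) they converge in $C^2_{\rm loc}$.

Subtracting the equations gives \eqref{eq:linear}, because over $B_{2d_k}$ both $H_k$ and $g_k^\pm$ tend uniformly to $H_0$. Finally, by the maximum principle, the first alternative in \eqref{eq:onesided} holds if $\min_{\pa B_{3d_k}}w\le0$, and the second holds otherwise.
\end{proof}

\subsection{The blow-up}
A tilde denotes dilation by $1/d_k$. For instance, $\tilde\Ga_k=\Ga_k/d_k$ and $\tilde u_k^\pm(y)=u_k^\pm(d_ky)/d_k$. By monotonicity, $\tilde\Ga_k$ converges to a stationary integral varifold $V$ in $\RR^{n+1}$ with bounded area ratios and $0\in\spt V$. Also, $K_k/d_k$ converges to a compact convex set $K\ni0$ of diameter $1$.

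\begin{lem}\label{lem:blowup}
The functions $\tilde u_k^\pm$ converge in $C^2_{\rm loc}(\RR^n\setminus K)$ to solutions $\tilde u^\pm$ of the minimal surface equation of the form \eqref{eq:expansion}, and $V$ has density $2$ at infinity. If $V$ has horizontal tangent planes almost everywhere, then $V$ is the plane $\{z=0\}$ with multiplicity two.
\end{lem}

\begin{proof}
Each $\tilde u_k^\pm$ either diverges locally uniformly or converges to a solution with bounded gradient. Since $\na v_k^\pm(d_ky)\to0$, \eqref{eq:onesided} shows that such a limit is bounded on one side near infinity. By (F2), its gradient tends to zero and \eqref{eq:expansion} holds.

Let $j\le2$ be the number of graphs that converge. Away from the vertical axis, which has measure zero, every tangent cone of $V$ at infinity is the horizontal plane with multiplicity $j$. So $V$ has density $j$ at infinity, and $j\ge1$. If $j=1$, then $V$ is the horizontal plane with multiplicity one, and Allard's theorem contradicts $0\in S_k$. Hence $j=2$.

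If the tangent planes of $V$ are horizontal, stationarity shows that its weight is invariant under horizontal translations. Thus $V$ is the sum of two horizontal planes. If they were distinct, Allard's theorem would again contradict $0\in S_k$.
\end{proof}

By Lemma \ref{lem:height}, the part of $\tilde\Ga_k$ over any fixed ball has bounded height. It therefore converges in Hausdorff distance to the corresponding part of $\spt V$.

\section{Regularity at a nondegenerate touching point}\label{sec:local}

\subsection{The blow-up is not flat}

\begin{prop}\label{prop:notflat}
$V$ is not the double plane $\{z=0\}$.
\end{prop}

\begin{proof}
Suppose that it is.

\smallskip
\emph{Step 1: linearization.} Set
$$
\eta_k=d_k^2+d_k|\na v_k^+(0)-\na v_k^-(0)|+\sum_\pm\ \osc_{3d_k\le|y|\le4d_k}w_k^\pm,\qquad L_k(y)=\tfrac12\big(\na v_k^+(0)+\na v_k^-(0)\big)\cdot y .
$$
Then $\eta_k/d_k\to0$ and $\na L_k\to0$. Let $c=\lim d_k^2/\eta_k$ and $\beta=\lim d_k(\na v_k^+(0)-\na v_k^-(0))/(2\eta_k)$. Define
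$$
f_k^\pm(y)=\pm\frac{(U_k^\pm-L_k)(d_ky)-(u_k^\pm-L_k)(3d_ke_1)}{\eta_k},\qquad
h_k^\pm(y)=\pm\frac{w_k^\pm(d_ky)-w_k^\pm(3d_ke_1)}{\eta_k}.
$$
Outside $K_k/d_k$ we have $f_k^\pm=P_k^\pm+h_k^\pm$, where by Lemma \ref{lem:comparison}
$$
P_k^\pm\to P^\pm:=\tfrac c2\,y\cdot Q^\pm y+\beta\cdot y+\text{const}\qquad\text{in }C^2_{\rm loc}(\RR^n).
$$

The functions $h_k^\pm$ are bounded on $\{3\le|y|\le4\}$. By \eqref{eq:onesided} and Harnack's inequality, they are locally bounded on $\{|y|\ge3\}$. Lemma \ref{lem:height} then shows that $f_k^\pm$ is locally bounded above in $\RR^n$. A second use of Harnack's inequality bounds $h_k^\pm$ locally in $\RR^n\setminus K$. There the rescaled coefficients in \eqref{eq:linear} tend to the identity in $C^1_{\rm loc}$, and the right-hand side tends to zero because $\eta_k\ge d_k^2$. So $h_k^\pm$ converges in $C^1_{\rm loc}(\RR^n\setminus K)$ to a harmonic function, which is bounded on one side near infinity.

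As in \cite{CIL}, consider the relaxed limits
$$
f^\pm(y)=\limsup_{k\to\infty,\ y'\to y}f_k^\pm(y')\in[-\infty,\infty).
$$
If a smooth $\phi$ touches $f^+$ strictly from above, then along a subsequence a vertical translate of the graph of $L_k+\eta_k\phi(\cdot/d_k)$ touches $\Ga_k$ from above, and the region above it is locally in $\Om_k$. Comparing mean curvatures gives $\eta_kd_k^{-2}(\Delta\phi+o(1))\ge H_0+o(1)$, hence $\Delta\phi\ge cH_0$. The same holds for $f^-$.

By \eqref{eq:Q}, the functions $f^\pm-P^\pm$ are therefore subharmonic in $\RR^n$. They are harmonic outside $K$ and bounded on one side near infinity. The Riesz decomposition and Liouville's theorem give
\begin{equation}\label{eq:riesz}
f^\pm(y)=\tfrac c2\,y\cdot Q^\pm y+\beta\cdot y+\int_KG(y-\xi)\,d\mu^\pm(\xi)+\text{const},
\end{equation}
with finite measures $\mu^\pm\ge0$ on $K$. By the definition of $\eta_k$, the quantities $c,\beta,\mu^+,\mu^-$ do not all vanish.

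\smallskip
\emph{Step 2: choice of a point of $K$.} We claim that there is a unit vector $e\in\RR^n$ such that $y\cdot e$ has a unique maximizer $y_*$ in $K$, and such that the numbers
$$
\kappa^\pm=e\cdot(cQ^\pm y_*+\beta)+2^{-n}\int_Ke\cdot(y_*-\xi)\,d\mu^\pm(\xi)
$$
satisfy $4\kappa:=\kappa^++\kappa^->0$.

If $c=0$ and $\mu^\pm=0$, then $\beta\ne0$, and almost every $e$ with $e\cdot\beta>0$ will do. Otherwise, let $y_1,y_2\in K$ maximize $(y_1-y_2)\cdot Q(y_1-y_2)$, and let $e$ be the direction of $Q(y_1-y_2)$. Since $Q$ is positive definite, $y_1$ and $y_2$ are the unique maximizers of $y\cdot e$ and of $-y\cdot e$. The values of $\kappa^++\kappa^-$ for $(e,y_1)$ and for $(-e,y_2)$ add up to
$$
c\,|Q(y_1-y_2)|+2^{-n}(\mu^++\mu^-)(K)\ e\cdot(y_1-y_2)>0 .
$$
So one of the two choices works.

\smallskip
\emph{Step 3: monotonicity of the limit.} Let $\gamma=\frac12(\kappa^+-\kappa^-)e$. We claim that there are $0<\ell\le1/6$ and $0<\tau\le\ell/8$ such that
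\begin{equation}\label{eq:mono}
f^\pm(p)-f^\pm(q)\mp\gamma\cdot(p-q)\ge\kappa|p-q|
\end{equation}
for all distinct $p,q\in B_{6\ell}(y_*)$ whose direction $\varsigma=(p-q)/|p-q|$ and midpoint $\bar p$ satisfy
\begin{equation}\label{eq:adm}
|p-y_*|\ge\ell,\qquad|\varsigma-e|\le2\tau,\qquad(\bar p-y_*)\cdot e\ge-2\tau .
\end{equation}

Since $y_*$ is the unique maximizer, for small $\tau$ every such $p$ has distance at least $\varrho$ from $K$, where $\varrho=\varrho(\ell)>0$. The function $G$ is a concave function of $|y|^2$, so that
\begin{equation}\label{eq:concave}
G(p)-G(q)\ge\frac{|p|^2-|q|^2}{2|p|^n}.
\end{equation}
For $\xi\in K$ we have $\varrho\le|p-\xi|\le2$ and $e\cdot(y_*-\xi)\ge0$. Hence
$$
G(p-\xi)-G(q-\xi)\ge|p-q|\,\frac{\varsigma\cdot(\bar p-\xi)}{|p-\xi|^n}\ge|p-q|\big(2^{-n}e\cdot(y_*-\xi)-6\tau\varrho^{-n}\big).
$$
The polynomial part of \eqref{eq:riesz} contributes $|p-q|\,\varsigma\cdot(cQ^\pm\bar p+\beta)$. The left-hand side of \eqref{eq:mono} is thus at least $(2\kappa-C\ell-C\tau\varrho^{-n})|p-q|$. It suffices to choose first $\ell$ and then $\tau$ small.

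\smallskip
\emph{Step 4: reflection.} We apply Lemma \ref{lem:chord} to $\tilde\Om_k$, with
$$
U=B_{5\ell}(y_*)\times(-1,1),\qquad D=3,\qquad \theta_k=\frac{\kappa\,\eta_k}{4d_k}\to0 .
$$
The mean curvature of $\tilde\Ga_k$ in $U$ is $O(d_k)$ and has oscillation $o(d_k)$, while $\theta_k\ge\kappa d_k/4$. So \eqref{eq:small} holds for large $k$.

Let $\Pi_k=\{z=\lambda_k\cdot y\}$, where $\lambda_k=\na L_k+\eta_k\gamma/d_k\to0$, and let $x_*=(y_*,0)$. Let $e_k\in\Pi_k$ be any unit vectors with $|e_k-(e,0)|\le\tau/8$, and take $t=x_*\cdot e_k-\tau/2$.

Consider a reversed chord $x=(p,z)$, $x'=(q,z')$ in $U$ with direction within $\theta_k$ of $e_k$ and with $\bar x\cdot e_k\ge t-3\theta_k$. For large $k$ it satisfies
$$
|\varsigma-e|\le\tau,\qquad(\bar p-y_*)\cdot e\ge-\tau,\qquad|z-z'-\lambda_k\cdot(p-q)|\le2\theta_k|p-q| .
$$
We claim that $|p-y_*|<\ell$ for large $k$. Otherwise, along a subsequence there are such chords with $|p_k-y_*|\ge\ell$. By \eqref{eq:chordgraph}, for one of the two signs,
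$$
f_k^\pm(p_k)-f_k^\pm(q_k)\mp\gamma\cdot(p_k-q_k)\le\tfrac\kappa2|p_k-q_k| .
$$
Let $p_k\to p$ and $q_k\to q$. Then $p\notin K$, so $f_k^\pm\to f^\pm$ in $C^1$ near $p$. If $p\ne q$, we contradict \eqref{eq:mono}, because $\limsup f_k^\pm(q_k)\le f^\pm(q)$. If $p=q$, then $\pa_\varsigma f^\pm(p)\mp\gamma\cdot\varsigma\le\kappa/2$ for the limit direction $\varsigma$, which contradicts \eqref{eq:mono} for the pairs $(p,p-s\varsigma)$ with small $s>0$. This proves the claim.

Now $\frac12|p-q|\,\varsigma\cdot e=(p-\bar p)\cdot e\le\ell+\tau$, so $|q-y_*|\le4\ell$. Moreover $z'=o(1)$ because $x'\notin\tilde\Om_k$, and hence $z=o(1)$. Thus the hypothesis of Lemma \ref{lem:chord} holds with $Z=\ol B_{4\ell}(y_*)\times[-\frac12,\frac12]$. Since the sequence $e_k$ was arbitrary, we conclude that for large $k$, and for all admissible $e_k$, there is no reversed chord in $U$ with direction $e_k$ and $(\bar x-x_*)\cdot e_k\ge-\tau/2$.

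\smallskip
\emph{Step 5: separation of the sheets.} Pick $\xi_k\in\tilde\Ga_k$ converging to $(y_*-\frac\tau4e,0)$. By Step 4, the points $\xi_k+se_k\in U$ with $s>0$ lie outside the closure of $\tilde\Om_k$. As $s$ and $e_k$ vary, they cover the part of the hyperplane $\xi_k+\Pi_k$ over a fixed ball $B=B_r(y_*)$.

This flat disk splits $\tilde\Ga_k\cap(B\times(-1,1))$ into an upper and a lower hypersurface. Each of them projects onto $B$, because the faces $B\times\{\pm1\}$ lie in $\tilde\Om_k$. Their areas add up to $2|B|+o(1)$. By the constancy theorem, each converges to $B\times\{0\}$ with multiplicity one. By Allard's theorem, $\tilde\Ga_k$ then has no steep points over $B_{r/2}(y_*)$ for large $k$. But $y_*$ is an extreme point of $K$, so it is a limit of points of $\pi(S_k)/d_k$. This is a contradiction.
\end{proof}

\subsection{The blow-up is a catenoid}

\begin{prop}\label{prop:catenoid}
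$V$ is a catenoid with vertical axis and multiplicity one.
\end{prop}

\begin{proof}
\emph{Step 1: the two ends have the same axis.} Write the expansions \eqref{eq:expansion} as
$$
\tilde u^\pm=b^\pm\pm a^\pm G(y)+\mathbf p^\pm\cdot y/|y|^n+\mathcal R^\pm .
$$
We apply the first variation formula to the part of $V$ over $B_\rho$, and let $\rho\to\infty$. The vector field $e_{n+1}$ gives $a^+=a^-=:a$. The field $z\,e_{n+1}$ gives
$$
\int_{\{|y|<\rho\}}\big(1-(\nu\cdot e_{n+1})^2\big)\,dV=a\,\rho^{1-n}\int_{\pa B_\rho}(\tilde u^+-\tilde u^-)+o(1).
$$
The left-hand side is nondecreasing in $\rho$, and it is eventually positive by Lemma \ref{lem:blowup} and Proposition \ref{prop:notflat}. Since $\tilde u^+\ge\tilde u^-$, we get $a>0$. The rotation field $z\,e_i-y_i\,e_{n+1}$ gives
$$
0=\sum_\pm\int_{\pa B_\rho}\Big(\tilde u^\pm\frac{y_i}\rho-y_i\,\pa_r\tilde u^\pm\Big)+o(1)=|\Sph^{n-1}|(\mathbf p^+_i+\mathbf p^-_i)+o(1).
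$$
Hence, after a horizontal translation,
\begin{equation}\label{eq:centered}
\tilde u^\pm=b^\pm\pm a\,G(y)+\mathcal R^\pm,\qquad|\mathcal R^\pm|+|y||\na\mathcal R^\pm|\le C|y|^{-n}.
\end{equation}

\smallskip
\emph{Step 2: symmetry.} Fix a horizontal unit vector $e$ and $t>0$. We claim that there is $\rho_0$ with the following property. For every $\rho>\rho_0$ there is $\kappa>0$ such that, for large $k$,
\begin{equation}\label{eq:far}
\pm\big(\tilde u_k^\pm(p)-\tilde U_k^\pm(q)\big)\ge\kappa|p-q|\qquad\text{whenever }\ \rho_0\le|p|\le\rho,\quad|p|^2-|q|^2\ge t|p-q| .
\end{equation}
Indeed, if $|q|\ge|p|/2$, then \eqref{eq:concave} and \eqref{eq:centered} give
$$
\pm\big(\tilde u^\pm(p)-\tilde u^\pm(q)\big)\ge\Big(\frac{at}{2|p|^n}-\frac{C}{|p|^{n+1}}\Big)|p-q|,
$$
and we use the $C^1$ convergence. If $|q|\le|p|/2$, then Lemma \ref{lem:height} on $B_{|p|/2}$ and \eqref{eq:centered} bound the left-hand side of \eqref{eq:far} from below by $\frac a2|p|^{2-n}-C|p|^{-n}-o(1)$. The claim follows.

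Let $U=B_\rho\times(-h,h)$, where $h-1$ exceeds the height of $\tilde\Ga_k$ over $B_\rho$. Let $\theta>0$ be small and independent of $k$. A reversed chord in $U$ as in the hypothesis of Lemma \ref{lem:chord} satisfies $|p|^2-|q|^2\ge t|p-q|$ and $|z-z'|\le2\theta|p-q|$. By \eqref{eq:chordgraph} and \eqref{eq:far}, it has $|q|<|p|<\rho_0$. Its endpoints therefore lie in $\ol B_{\rho_0}\times[\frac12-h,h-\frac12]$.

The mean curvature of $\tilde\Ga_k$ tends to zero, so Lemma \ref{lem:chord} applies for large $k$. It shows that the reflection of $\tilde\Om_k\cap U\cap\{x\cdot e>t\}$ in the hyperplane $\{x\cdot e=t\}$ is contained in $\tilde\Om_k$. Let $E$ be the $L^1_{\rm loc}$ limit of $\tilde\Om_k$. We let $k\to\infty$, then $h,\rho\to\infty$, then $t\to0$, and we repeat the argument with $-e$. It follows that $E$ is symmetric in $\{x\cdot e=0\}$. As $e$ is arbitrary, $E$ is rotationally symmetric.

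\smallskip
\emph{Step 3: regularity.} The varifold $V$ has density $2$ at infinity and is not a cone. By monotonicity, its density is less than $2$ everywhere, hence equal to $1$ almost everywhere. Near a point of density one, Allard's theorem shows that $\tilde\Ga_k$ is a single graph, so $E$ lies on exactly one side of $\spt V$. Therefore $\spt V$ is the support of the perimeter measure of $E$, and $V$ is rotationally symmetric.

At a point off the axis, any tangent cone is invariant under $n-1$ translations. So it is a stationary union of half-hyperplanes, with total multiplicity at most three. Three half-hyperplanes are impossible, since the blow-up of $E$ would change side across each of them. Thus the cone is a hyperplane of multiplicity one, and $V$ is regular off the axis.

Each component of $\spt V\cap\{y\ne0\}$ is then a minimal hypersurface of revolution that is closed in $\{y\ne0\}$, that is, a catenoid or a punctured horizontal plane. Since $V$ has exactly the two ends \eqref{eq:centered}, with $a>0$, it is a catenoid.
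\end{proof}

\subsection{Between the two scales}

\begin{proof}[Proof of Theorem \ref{thm:local}]
It remains to prove (b) when $S_k\ne\emptyset$. Let $x_k/d_k$ and $a_k/d_k$ be the center and the waist radius of $V$. Proposition \ref{prop:catenoid}, Allard's theorem, (F1) and Lemma \ref{lem:height} give (N1). The steep part of $\Cat$ lies over a compact subset of $B_2$. Hence $\Ga_k$ consists of the graphs $u_k^\pm$ outside $B_{2a_k}(y_k)$.

Let $w$ be $w_k^+$ or $-w_k^-$, and let $\mathbf a$ be the corresponding matrix in \eqref{eq:linear}. By (N1), we can fix $R\ge2$ so that $\pa_rw>0$ and $\mathbf a\na w\cdot y>0$ on $\pa B_{Rd_k}$ for large $k$. The flux $\Phi=\int_{\pa B_s}\mathbf a\na w\cdot y/s$ does not depend on $s\in[Rd_k,r_0]$, and $0<\Phi\le Cd_k^{n-1}$. By the maximum principle, $w\le0$ for $|y|\ge Rd_k$, and
\begin{equation}\label{eq:two}
w\le\max_{\pa B_s}w\ \text{ in }B_s\setminus B_{Rd_k},\qquad w\ge\min_{\pa B_s}w\ \text{ in }B_{r_0}\setminus B_s .
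\end{equation}

For $4Rd_k\le r\le r_0/8$, put $\mathcal A=B_{2r}\setminus B_r$ and $\mathcal A'=B_{4r}\setminus B_{r/2}$. By \eqref{eq:two} and Harnack's inequality, $\osc_{\mathcal A'}w\le C\osc_{\mathcal A}w$. Test \eqref{eq:linear} in $B_{r_0}\setminus B_{Rd_k}$ with $w$ truncated at its extreme values on $\mathcal A'$. The flux density has a sign on the inner boundary and $w=0$ on the outer one, so we get
$$
\int_{\mathcal A'}|\na w|^2\le C\,\Phi\osc_{\mathcal A'}w .
$$
Local boundedness and Poincar\'e's inequality give $(\osc_{\mathcal A}w)^2\le Cr^{2-n}\int_{\mathcal A'}|\na w|^2$. Therefore
$$
\osc_{\mathcal A'}w\le Cd_k^{n-1}r^{2-n}.
$$

By (F1), $\mathbf a$ is uniformly H\"older continuous at the scale $r$. Hence $|\na w|\le C(d_k/r)^{n-1}$ in $\mathcal A$. Since $v_k^\pm\to u^\pm$ in $C^1$, this gives (N2). The remaining ranges of $|y|$ are covered by (N1) and by the smooth convergence away from the origin.

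Finally, subtract the equations for $u_k^\pm$ and $v_k^\pm$ in nondivergence form. Since $\na^2v_k^\pm$ is locally bounded, $w$ solves an equation whose right-hand side is $O(|\na w|)$. The interior $W^{2,n}$ estimate gives $\|\na^2w\|_{L^n(\mathcal A)}\le C(d_k/r)^{n-1}$. Summing over dyadic annuli, we find that for large $R'$ and small $r'$
$$
\int_{\Ga_k\cap\{R'd_k\le|y|\le r'\}}|A|^n\le C(r')^n+C(R')^{-n(n-1)} .
$$
Together with (N1), this proves \eqref{eq:energy}.
\end{proof}

\section{Topological rigidity in the Soap Bubble Theorem}\label{sec:global}

We use the following consequence of \cite[Theorem 1.1]{CM}. Let $\Om_k$ be bounded connected $C^2$ domains with bounded perimeters such that $n|\Ga_k|/((n+1)|\Om_k|)\to n$ and $\|H_k-n\|_{L^\infty}\to0$. Then, up to translations and a subsequence, there are finitely many unit balls with disjoint interiors such that $\Om_k$ converges to their union in measure, and $\Ga_k$ converges to the union of their boundaries in area and in Hausdorff distance.

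\begin{proof}[Proof of Theorem \ref{thm:main}]
By monotonicity, the diameters of the $\Ga_k$ are bounded. Minkowski's identity gives, for $x_0\in\Ga_k$,
$$
n|\Ga_k|-n(n+1)|\Om_k|=\int_{\Ga_k}(H_k-n)\,(x-x_0)\cdot\nu=O(\ve_k)|\Ga_k| .
$$
So the result just quoted applies. Let $c_1,\dots,c_m$ be the centers of the limit balls. Away from the touching points, Allard's theorem and (F1) give $C^2$ convergence with multiplicity one. At each touching point Theorem \ref{thm:local} applies, after a rigid motion and a dilation. Let $\cE$ be the set of points at which alternative (b) holds. This gives (i), the first part of (ii), and the limit in (iii).

By (N1) and (N2), on each neck the map $x\mapsto(y-y_k)/|y-y_k|$ is a submersion onto $\Sph^{n-1}$ whose fibers are intervals. So $\Ga_k$ is obtained from $m$ spheres by removing two round disks for each $p\in\cE$ and attaching a copy of $\Sph^{n-1}\times[0,1]$ by the standard identifications. Since $\Ga_k$ is connected, so is the graph of $\cE$. Since $\Ga_k$ is orientable, (iii) follows.

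To estimate the radii, let $\bar a_k=\max_pa_{k,p}$. Cut each neck along the hyperplane of its waist. We obtain $m$ pieces $\Ga_{k,i}$, with outer conormals $\eta$. Each piece is closed up by flat disks of radius $O(\bar a_k)$, so $\int_{\Ga_{k,i}}\nu=O(\bar a_k^n)$. Therefore
$$
\int_{\pa\Ga_{k,i}}\eta=-\int_{\Ga_{k,i}}H_k\,\nu=O(\ve_k)+O(\bar a_k^n).
$$
By (N1), a neck at $p$ between the balls $i$ and $j$ contributes $|\Sph^{n-1}|\,a_{k,p}^{n-1}\big(\frac12(c_j-c_i)+o(1)\big)$ to the left-hand side. Take the scalar product with $c_i$ and sum over $i$. As $|c_i-c_j|=2$, we get
$$
2|\Sph^{n-1}|\sum_{p\in\cE}a_{k,p}^{n-1}\le C\ve_k+o(\bar a_k^{n-1}),
$$
which completes (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
If the statement fails, we apply Theorem \ref{thm:main} to a sequence of counterexamples with $\ve_k\to0$. Then $m\le\Lambda$. By comparing volumes, each ball touches at most $3^{n+1}-1$ others, so $b\le\#\cE\le3^{n+1}\Lambda/2$. If $\Lambda<3$, then $m\le2$ and $b=0$. This is a contradiction.
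\end{proof}

\section{Optimality}\label{sec:sharp}

Let $\sigma(y)=1-\sqrt{1-|y|^2}$, so that two tangent unit spheres are given by $z=\pm\sigma(y)$ near their touching point. We set $\|g\|_\om=\|g\|_{L^\infty}+[g]_\om$. Note that $\|g\|_\om\le C\|g\|_{C^1}$ for functions on $\RR^n$.

We first recall how to open a neck. For small $a>0$, define the radial function $\sigma_a$ on $a\le r\le1/2$ by
$$
\frac{\sigma_a'}{\sqrt{1+(\sigma_a')^2}}=r+\frac{a^{n-1}(1-a)}{r^{n-1}},\qquad\sigma_a(a)=0 .
$$
The graphs of $\pm\sigma_a$ form a smooth piece of an unduloid, with $H=n$. As $a\to0$, we have $\sigma_a\to\sigma$ smoothly on compact subsets of $\{0<r\le1/2\}$. Suppose that two sheets coincide with $z=\pm\sigma$ near a point. Using a cutoff in a fixed small annulus, we can replace $\sigma$ by $\sigma_a$, which joins the sheets by one neck, or by $\sigma+a$, which separates them. In both cases the change in $H$ is supported over that annulus and tends to zero in $C^1$ as $a\to0$.

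\begin{proof}[Proof of Theorem \ref{thm:sharp} (ii)]
Join the spheres at the points of $\cE$, separate them at the other touching points, and let $a\to0$.
\end{proof}

\begin{lem}\label{lem:interp}
Let $\om$ be a modulus that is not Dini. Let $u_0,u_1$ be smooth near $0\in\RR^n$, vanish there together with their gradients, and satisfy $\Delta u_0(0)=\Delta u_1(0)$. For every $\ve,r>0$ there is a smooth, radially nonincreasing $\chi:\RR^n\to[0,1]$, equal to $1$ near $0$ and supported in $B_r$, such that $u=(1-\chi)u_0+\chi u_1$ satisfies $\|\cM u-\cM u_0\|_\om\le\ve$.
\end{lem}

\begin{proof}
Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We may take $r$ as small as we like. Since $\sum_i\om(2^{-i})=\infty$, there is a finite sum $\chi(y)=\sum_it_i\,\zeta(2^i|y|)$, supported in $B_r$, with $\sum_it_i=1$ and $0\le t_i\le\ve\,\om(2^{-i})$. Then $|y|^j|\na^j\chi|\le C\ve\,\om(|y|)$ for $j=1,2,3$.

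Let $g=\cM u-\cM u_0$. We have $u_1-u_0=O(|y|^2)$ and $\Delta(u_1-u_0)=O(|y|)$, while $\cM u-\Delta u$ is linear in $\na^2u$ with coefficients vanishing to second order in $\na u$. Hence
$$
|g|+|y||\na g|\le C\ve\,\om(|y|)+C|y| ,
$$
with $C$ independent of $r$ and of $\ve\le1$. As $\om$ is not Dini, $\om(s)/s\to\infty$ when $s\to0$. So the last term is absorbed for small $r$.

To bound $|g(y)-g(y')|$, we use the estimate for $|g|$ if $|y-y'|\ge|y|/2$, and the estimate for $|\na g|$ otherwise. By the concavity of $\om$ we get $\|g\|_\om\le C\ve$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp} (i)]
We start from two tangent unit spheres, and modify the sheets $z=\pm u(y)$ near the touching point four times. Each modification changes $\cM u$ by an arbitrarily small amount in the norm $\|\cdot\|_\om$, and changes the area arbitrarily little. Write $y=(y_1,y')$.

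First, apply Lemma \ref{lem:interp} with $u_0=\sigma$ and $u_1=\frac{n}{2(n-1)}|y'|^2$. The resulting $u$ satisfies $u\ge|y'|^2/2$. It vanishes exactly on a segment $J$ of the $y_1$-axis, and it equals $u_1$ near the relative interior of $J$.

Second, choose interior points $p_j=(s_j,0)$ of $J$, for $j=0,\dots,b$. Choose a smooth $W\ge0$ on $\RR$ that vanishes exactly at the $s_j$, with $W''(s_j)=2$, and a cutoff $0\le\xi\le1$ equal to $1$ near $J$. For small $t>0$, the function
$$
u+t\,\xi(y)\Big(W(y_1)-\frac{|y'|^2}{n-1}\Big)
$$
is nonnegative and vanishes exactly at $p_0,\dots,p_b$. At these points its Laplacian equals $n$.

Third, apply Lemma \ref{lem:interp} at each $p_j$, with $u_1=\sigma(\cdot-p_j)$. The two sheets now touch exactly at $b+1$ points, and near each of them they coincide with two tangent unit spheres.

Fourth, open a neck at each of these points. The resulting hypersurface is smooth, embedded, and diffeomorphic to $\#^b(\Sph^1\times\Sph^{n-1})$. On both modified sheets, $H-n$ is the same function of $y$, which is small in $\|\cdot\|_\om$ and has small support. Elsewhere $H=n$. The required bounds follow.
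\end{proof}

\section{Additional remarks}\label{sec:remarks}

\subsection{Capillary drops}
One motivation of \cite{CM} is the shape of volume-constrained critical points of $|\pa\Om|+\int_\Om g$. They satisfy $H=\lambda-g$ for a constant $\lambda$. Suppose that $g$ is bounded and Dini continuous, and consider drops with connected $C^2$ boundaries for which $\lambda\to\infty$ and $\lambda^n|\pa\Om|$ stays bounded. After dilation by $\lambda/n$, they satisfy the assumptions of Theorem \ref{thm:main}. Hence such drops have bounded topology, and consist of spheres joined by single catenoidal necks. No stability or minimality is required.

\subsection{Convex cones and the limits of our results}
Since Theorem \ref{thm:local} is local, it also applies in the setting of \cite{Pog}, at every nondegenerate touching point in the interior of the cone. We have not treated touching points on the boundary of the cone, nor degenerate touching points. Our arguments use compactness, so the threshold $\ve$ in Corollary \ref{cor:top} is not explicit. Apart from the bound on the neck radii, we do not address the question raised in \cite{Pog} of the optimal exponents for the distance to a union of balls.

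\end{document}
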